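\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{definition}{\sc Definition}[section]
\newtheorem{remark}{\sc Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cn}[1]{[\![#1]\!]}
\allowdisplaybreaks

\title[Magnetic blow-up at a splash]{Blow-up of the vacuum magnetic field at splash singularities of the plasma--vacuum problem in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study self-intersections of the interface between an incompressible, non-resistive plasma and a vacuum that carries a magnetic field, in three dimensions. For a viscous plasma and every $\beta\in(0,1/4)$ we construct smooth unforced solutions whose interface touches itself at a finite time $T$, while the vacuum field blows up at the exact rate $(T-t)^{-\beta}$. The exponent is determined by the ratio $k$ of the principal curvatures at the contact point, and the construction reaches every $k$ above a threshold $k_*$. Conversely, with or without viscosity, an arbitrarily weak vacuum field excludes all regular splashes with $k<k_*$ in the same symmetry class. Without any symmetry we prove that, for each nondegenerate splash domain, the vacuum fields with which it can be reached regularly lie in a proper closed subspace.
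\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal D\subset\R^3$ be a ball centered at the origin. A plasma occupies $\Omega(t)\Subset\mathcal D$, and $V(t)=\mathcal D\setminus\overline{\Omega(t)}$ is a vacuum. The velocity $u$, the magnetic field $H$ and the total pressure $P$ of the plasma, and the magnetic field $h$ of the vacuum, satisfy
\begin{subequations}\label{mhd}
\begin{alignat}{2}
u_t+u\cdot\nabla u+\nabla P&=H\cdot\nabla H+\nu\Delta u\quad&&\text{in }\Omega(t),\label{mom}\\
H_t+u\cdot\nabla H&=H\cdot\nabla u&&\text{in }\Omega(t),\\
\dv u=\dv H&=0&&\text{in }\Omega(t),\\
\curl h=0,\quad \dv h&=0&&\text{in }V(t).
\end{alignat}
\end{subequations}
Here $\nu\ge0$ is the viscosity. Let $n$ be the outer normal of $\Gamma(t)=\p\Omega(t)$, let $\mathcal V$ be its normal velocity, and put $\Def u=\nabla u+\nabla u^T$. The interface conditions are
\begin{equation}\label{bc}
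\mathcal V=u\cdot n,\qquad H\cdot n=h\cdot n=0,\qquad (P-\nu\Def u)\,n=\tfrac12|h|^2n\qquad\text{on }\Gamma(t).
\end{equation}
Except in Theorem \ref{thm3}, $\Omega(t)$ is an unknotted solid torus and the wall is a perfect conductor. By Faraday's law the flux through a disc $\Sigma(t)$ spanning the hole of the torus is then a constant $\Phi$:
\begin{equation}\label{wall}
h\cdot n=0\ \text{ on }\p\mathcal D,\qquad \int_{\Sigma(t)}h\cdot n\,dS=\Phi .
\end{equation}
These conditions determine $h$ from $\Omega(t)$. The system \eqref{mhd}--\eqref{wall} has no forcing, and its energy $\int_{\Omega(t)}(|u|^2+|H|^2)+\int_{V(t)}|h|^2$ does not increase.

Splash singularities were discovered for planar water waves by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG1}. They were constructed for the 3D Euler equations by Coutand and Shkoller \cite{CS1}, and for the Navier--Stokes equations in \cite{CCFGG2,CS3}. A second fluid in the gap can exclude them \cite{FIL,CS2}; see \cite{Hao} for a conditional result involving a conducting fluid. It is natural to ask whether a magnetic field can do the same. When $h\equiv0$ it does not. This was shown for viscous plasmas by Hao and Yang \cite{HY} in 2D and by Hong, Luo and Zhao \cite{HLZ} in 3D, and for ideal plasmas with surface tension by Luo and Yang \cite{LY}. In these works the closing gap contains no field.

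The only splash construction with $h\not\equiv0$ known to us is that of C\'ordoba, Enciso and Hernandez \cite{CEH} for the planar ideal problem. There $h$ vanishes to infinite order at the contact point, and the solution loses analyticity but stays bounded in a Sobolev space of any prescribed order. For the local theory of plasma--vacuum interfaces we refer to \cite{ST,SWZ,LX}, and to \cite{Sol2} for resistive fluids in multiply connected domains.

We show that three dimensions are different. A point contact does not disconnect the vacuum. The field has to pass around the contact point through a thinning layer, and it becomes unbounded there. The shape of the contact then decides whether the plasma can overcome the singular magnetic pressure.

We write $x=(y,z)$, $y=(y_1,y_2)=(r\cos\theta,r\sin\theta)$.

\begin{definition}\label{def1}
A solution which is smooth for $0\le t<T$ forms a \emph{regular splash} at time $T$ if the following hold.
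\begin{enumerate}
\item $u$ and $H$ are bounded.
\item For some $\gamma\in(0,1)$, the surfaces $\Gamma(t)$ have parametrizations converging in $C^{2,\gamma}$, as $t\uparrow T$, to an immersed surface $\Gamma_*\subset\mathcal D$ with exactly one double point.
\item In Cartesian coordinates centered at that point, the two sheets of $\Gamma_*$ are graphs $z=Q_\pm(y)+o(r^2)$ with the vacuum between them, where $Q_\pm$ are quadratic forms and $Q=\frac12(Q_+-Q_-)$ is positive definite.
\end{enumerate}
\end{definition}

No bound on $h$, $P$, $\nabla u$ or $\nabla H$ is required. We call a set, a map or a vector field \emph{symmetric} if it is invariant, or equivariant, under the three coordinate reflections. A \emph{ring} is a symmetric unknotted solid torus whose vacuum region meets the plane $\{y_2=0\}$ in a disc $\Sigma\ni0$ and an annulus $\Sigma'$. A regular splash is \emph{symmetric} if every $\Omega(t)$ is a ring and the sheets touch at the origin with tangent plane $\{z=0\}$. Then $Q$ is a multiple of $ky_1^2+y_2^2$, and we call $k>0$ the \emph{aspect ratio} of the splash.

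Let $\lambda(k)$ be the lowest eigenvalue of
\begin{equation}\label{SL}
-(Q_k\psi')'=\lambda Q_k\psi,\qquad\psi(0)=\psi(\pi)=0,\qquad Q_k(\theta)=k\cos^2\theta+\sin^2\theta,
\end{equation}
and define $\alpha(k)>0$ by $\alpha(\alpha+2)=\lambda(k)$. By Lemma \ref{lem-alpha}, $\alpha$ is continuous and strictly increasing, $\alpha(1)=\sqrt2-1$, and $\alpha(k)\to1$ as $k\to\infty$. We define $k_*$ by $\alpha(k_*)=1/2$. One has $k_*\ge11/7$.

\begin{theorem}[Finite-time blow-up]\label{thm1}
Let $\nu>0$ and $\beta\in(0,1/4)$, and let $k>k_*$ be given by $\alpha(k)=1-2\beta$. There is $C>0$ such that, for all small $\ep>0$ and all $0<|\Phi|\le\ep^2$, the problem \eqref{mhd}--\eqref{wall} has a solution with the following properties.
\begin{enumerate}
\item It is $C^\infty$ up to the boundary for $0\le t<T$, where $1<T<3$. At $t=0$ one has $\|u\|_{C^1}+\|H\|_{C^1}+\|h\|_{L^\infty}\le C\ep$, and $H\not\equiv0$ on $\Gamma(0)$.
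\item It forms a symmetric regular splash with aspect ratio $k$ at time $T$.
\item For $0\le t<T$,
\[
\frac{|\Phi|}{C\,(\ep(T-t))^{\beta}}\le\|h(t)\|_{L^\infty(\Gamma(t))}\le\|h(t)\|_{L^\infty(V(t))}\le\frac{C\,|\Phi|}{(\ep(T-t))^{\beta}} .
\]
\end{enumerate}
\end{theorem}

By \eqref{bc}, the normal stress in the plasma blows up like $(T-t)^{-2\beta}$. The range $k>k_*$ is optimal up to its endpoint.

\begin{theorem}[The threshold]\label{thm2}
Let $\nu\ge0$ and $\Phi\ne0$. If a solution of \eqref{mhd}--\eqref{wall} forms a symmetric regular splash, then $\|h(t)\|_{L^\infty(\Gamma(t))}\to\infty$ and the aspect ratio satisfies $k\ge k_*$. In particular, no round contact $(k=1)$ can be reached in this way, however small $\Phi$ is.
\end{theorem}

The obstruction does not depend on symmetry, on the topology of the plasma, or on the conditions at the wall. Let $\Gamma_*$ be a surface as in Definition \ref{def1} whose vacuum region $V_*$ is connected. Let $\mathcal H\subset L^2(V_*)$ be the Hilbert space of curl-free and divergence-free fields which are tangent to $\Gamma_*\setminus\{0\}$ and have a single-valued potential near the contact point $0$. Nothing is imposed on $\p\mathcal D$, so externally applied fields are included. Put
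\[
\mathcal H_0=\Big\{h\in\mathcal H:\ \int_{V_*\cap B(0,\rho)}|h|^2=O(\rho^{\,c})\text{ as }\rho\to0,\text{ for every }c<3\Big\}.
\]

\begin{theorem}[A generic vacuum field excludes a given splash]\label{thm3}
Let $\nu\ge0$.
\begin{enumerate}
\item For every such $\Gamma_*$, $\mathcal H_0$ is a proper closed subspace of $\mathcal H$.
\item Suppose that a solution of \eqref{mhd}--\eqref{bc} forms a regular splash with limit $\Gamma_*$, and that $h(t)$ is bounded in $L^2$ and converges to $h_*$ locally uniformly in $V_*$. Then $h_*\in\mathcal H_0$. Under \eqref{wall}, the two hypotheses on $h(t)$ hold automatically.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not decide the endpoint $k=k_*$, and our construction needs $\nu>0$. Theorems \ref{thm2} and \ref{thm3} do not exclude degenerate contacts, or contacts at which the velocity or the curvature blows up. The genericity in Theorem \ref{thm3} refers to the final field for a fixed final domain, not to the initial data.
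\end{remark}

The number $1/2$ has a simple explanation. When the gap has width $\ell$, the field has size $\rho^{\alpha-1}$ with $\rho=(\ell+r^2)^{1/2}$. At scale $\rho$, the pressure $\rho^{2\alpha-2}$ acts on an area $\rho^2$ during a time $\rho^2$ and accelerates a mass $\rho^3$. It therefore changes the velocity by $\rho^{2\alpha-1}$. For $\alpha<1/2$ we turn this count into a contradiction by a local momentum balance. For $\alpha>1/2$ we estimate the velocity in a parabolic norm which is allowed to diverge as $t\uparrow T$, but so slowly that the flow map converges in $C^{2,\gamma}$. This is the regularity needed to control the exponent $\alpha$, so the argument closes.

Several ingredients are borrowed. At a fixed time the potential of $h$ solves the insulated conductivity problem. Its blow-up exponent and the associated eigenvalue problem on the circle were found by Dong, Li and Yang \cite{DLY1,DLY2}; see also \cite{Yun,LZ}. We prove the static bounds we use, because we need them two-sided, at top-order regularity, and together with a time derivative. Starting from an almost touching domain is the strategy of \cite{CCFGG2,CS3,HLZ}. We also use regularizing changes of variables as in \cite{Lannes}, the parameter trick of \cite{Ang}, and a three-annulus argument of the kind used in \cite{Simon}.

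Section \ref{sec2} contains the linear tools, and Section \ref{sec3} describes the data. Section \ref{sec4} gives the Lagrangian formulation and the estimates up to contact. The three theorems are proved in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

\subsection{Some notations}
We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. The constants never depend on $\ep$, $\Phi$, the time, or the width of the gap. In Sections \ref{sec2}--\ref{sec4}, $\Omega$ is a compact connected three-manifold with smooth boundary $\Gamma$ and outer normal $N$, immersed in $\R^3$ by a map denoted $\mathrm{id}$. This allows two boundary sheets to touch. Korn's inequality and the Sobolev, trace and elliptic estimates are proved in charts, so they hold on $\Omega$. The norms of $H^m(\Omega)$ and $H^m(\Gamma)$ are $\|\cdot\|_m$ and $\|\cdot\|_{m,\Gamma}$. For a number $\gamma\in(0,1/2)$, to be fixed in \eqref{par}, we put
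\[
s=\tfrac72+\gamma,\qquad\sigma=\tfrac s2-1=\tfrac34+\tfrac\gamma2<1 .
\]
Thus $H^s\subset C^{2,\gamma}$, $H^{s-2}\subset L^\infty$ and $H^{s-3}\subset L^3$.

\subsection{Parabolic Sobolev spaces}
For $0<\tau\le5$ let $I_\tau=(-\infty,\tau)$. Let $K^m$ be the space of functions in $L^2(I_\tau;H^m)\cap H^{m/2}(I_\tau;L^2)$ which vanish for $t<0$. With $\Delta_\kappa F=F(\cdot)-F(\cdot-\kappa)$, the squared seminorm of $H^c(I_\tau;E)$, $0<c<1$, is $\int_0^\infty\|\Delta_\kappa F\|^2_{L^2(I_\tau;E)}\kappa^{-1-2c}d\kappa$. We use the standard facts \cite{LM}
\begin{gather*}
K^m\subset H^c_tH^{m-2c}\quad(0\le 2c\le m),\qquad K^s\subset C_tH^{s-1},\\
\nabla:K^m\to K^{m-1},\qquad \p_t:K^m\to K^{m-2},\qquad \operatorname{tr}:K^{s-1}\to K^{s-3/2}(\Gamma).
\end{gather*}
The constants do not depend on $\tau$, since $I_\tau$ is a half-line. With $H^{-1}=(H^1_0)'$, set
\begin{align*}
\mathbb X_\tau&=\{(v,q):\ v\in K^s,\ \nabla q\in K^{s-2},\ q|_\Gamma\in K^{s-3/2}(\Gamma)\},\\
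\mathbb Y_\tau&=K^{s-2}\times\big(L^2_tH^{s-1}\cap H^{s/2}_tH^{-1}\big)\times K^{s-3/2}(\Gamma),\\
\mathcal L(v,q)&=\big(v_t-\nu\Delta v+\nabla q,\ \dv v,\ \nu\Def v\,N-qN\big),
\end{align*}
where all functions vanish for $t<0$. The next lemma is classical (cf.\ \cite{Beale}). We recall the short proof for vanishing initial data.

\begin{lemma}\label{lem-stokes}
For $\nu>0$, $\mathcal L:\mathbb X_\tau\to\mathbb Y_\tau$ is an isomorphism, with bounds independent of $\tau$. If the data vanish for $t<\tau_0$, so does the solution.
\end{lemma}

\begin{proof}
Let the data be $(F,G,d)$. Subtracting $\nabla\Delta_D^{-1}G\in K^s$, where $\Delta_D$ is the Dirichlet Laplacian, we may assume $G=0$. Extend the data to $t\in\R$ with compact support and take the Laplace transform on the line $\operatorname{Re}\zeta=1$. The problem
\[
\zeta(v,\xi)+\tfrac\nu2(\Def v,\Def\xi)=(F,\xi)+(d,\xi)_\Gamma\qquad(\xi\in H^1,\ \dv\xi=0)
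\]
is coercive by Korn's inequality, and it determines $v$ and a pressure $q$. Taking $\xi=v$ and using $\|v\|^2_{0,\Gamma}\lesssim\|v\|_0\|v\|_1$, we get $|\zeta|\|v\|_0\lesssim\|F\|_0+|\zeta|^{1/4}\|d\|_{0,\Gamma}$. Regularity for the stationary traction problem \cite{ADN} gives
\[
\|v\|_s+\|q\|_{s-1}\lesssim\|F\|_{s-2}+\|d\|_{s-3/2,\Gamma}+|\zeta|\|v\|_{s-2}.
\]
The last term is at most $c\|v\|_s+C_c|\zeta|^{s/2}\|v\|_0$ for any $c>0$. Plancherel's theorem now bounds $v$ in $K^s$, and the equations bound $\nabla q$ and $q|_\Gamma$. The estimates hold on $\operatorname{Re}\zeta\ge1$, so the solution vanishes for $t<0$. Uniqueness and the last assertion follow from the energy identity.
\end{proof}

For coefficients we use the algebra norm $\cn b=\sup_{t<\tau}(\|b\|_{s-1}+\|b_t\|_{s-3})$.

\begin{lemma}\label{lem-prod}
If $b$ is independent of $t$ for $t<0$, then
\begin{gather}
\|bF\|_{K^{s-2}}\lesssim\cn b\,\|F\|_{K^{s-2}},\label{prod1}\\
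\|b\nabla v\|_{K^{s-1}}+\|bv\|_{H^{s/2}_tL^2}\lesssim\cn b\,\|v\|_{K^s}+\|b_t\|_{K^{s-2}}\sup_t\|v\|_{s-2}.\label{prod2}
\end{gather}
\end{lemma}

\begin{proof}
The spatial norms are controlled because $H^{s-2}$ and $H^{s-1}$ are algebras. We have $\|\Delta_\kappa b\|_0\lesssim\min(\kappa,1)\cn b$ and, by interpolation, $\|\Delta_\kappa b\|_{L^\infty}\lesssim\min(\kappa,1)^{1/2}\cn b$. The first bound gives \eqref{prod1}, as $F\in L^2_tL^\infty$ and $\sigma<1$.

For \eqref{prod2} we must bound $b\nabla v_t+b_t\nabla v$ in $H^{\sigma-1/2}_tL^2$ and $bv_t+b_tv$ in $H^\sigma_tL^2$. The term $b\nabla v_t$ is handled by the second bound on $\Delta_\kappa b$, as $\sigma-\frac12<\frac12$, and $bv_t$ by \eqref{prod1}. For the other two,
\begin{align*}
\|\Delta_\kappa(b_t\nabla v)\|_0&\lesssim\|\Delta_\kappa b_t\|_1\sup_t\|\nabla v\|_{L^3}+\sup_t\|b_t\|_{L^3}\|\Delta_\kappa v\|_2,\\
\|\Delta_\kappa(b_tv)\|_0&\lesssim\|\Delta_\kappa b_t\|_0\sup_t\|v\|_{L^\infty}+\sup_t\|b_t\|_{L^3}\|\Delta_\kappa v\|_1 .
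\end{align*}
We conclude by $K^{s-2}\subset H^{\sigma-1/2}_tH^1\cap H_t^\sigma L^2$ and $K^s\subset H^\sigma_tH^2$.
\end{proof}

\subsection{The exponent $\alpha$}

\begin{lemma}\label{lem-alpha}
The function $\lambda(k)$ is locally Lipschitz and strictly increasing. Moreover $\lambda(1)=1$, $\lambda(k)\le(3k+1)/(k+3)<3$, and $\lambda(k)\to3$ as $k\to\infty$.
\end{lemma}

\begin{proof}
The Lipschitz property follows from the Rayleigh quotient, and the upper bound by inserting $\sin\theta$ in it. The ground state $\psi>0$ is even about $\pi/2$, so
\begin{equation}\label{psi1}
Q_k\psi'(\theta)=\lambda\int_\theta^{\pi/2}Q_k\psi>0\qquad(0<\theta<\pi/2).
\end{equation}
On this interval $Q_k'/Q_k$ is strictly decreasing in $k$. Hence $-(Q_{\tilde k}\psi')'>\lambda(k)Q_{\tilde k}\psi$ there if $\tilde k>k$. Testing with the ground state for $\tilde k$ gives $\lambda(\tilde k)>\lambda(k)$.

Normalize $\psi(\pi/2)=1$. For $k\ge1$, $Q_k$ is nonincreasing on $(0,\pi/2)$, so \eqref{psi1} gives $|\psi'|\le3\pi/2$. As $k\to\infty$ a subsequence converges to a Lipschitz solution $\psi\ge0$ of $-(\cos^2\theta\,\psi')'=\lambda_\infty\cos^2\theta\,\psi$ with $\psi(0)=0$ and $\psi(\pi/2)=1$. Testing with $\sin\theta$ gives $\lambda_\infty=3$.
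\end{proof}

Since $\lambda(k_*)=5/4$, the lemma implies $k_*\ge11/7$. The odd extension of $\psi$ is a smooth periodic eigenfunction, and $\psi\approx\sin\theta$ on $(0,\pi)$. If $Q$ is a multiple of $ky_1^2+y_2^2$ and $L=Q^{-1}\dv_y(Q\nabla_y\,\cdot\,)$, then
\begin{equation}\label{Lr}
L(r^b\psi)=\big(b(b+2)-\alpha(\alpha+2)\big)r^{b-2}\psi,\qquad L(r^{-1})=-r^{-3}.
\end{equation}

\subsection{Elliptic estimates in a thin cell}
Let $S=\{|Y|<1/2\}\times(0,1)$, with coordinates $(Y,Z)$. For $0<\rho\le1$ put $\nabla^\rho=(\nabla_Y,\rho^{-1}\p_Z)$. We write $L^pH^m$ for $L^p_ZH^m_Y$.

\begin{lemma}\label{lem-cell}
Let $M$ be a uniformly positive symmetric matrix, bounded in $L^\infty H^{s-3/2}$. Suppose that $W=\nabla^\rho\vp$ satisfies
\[
\int_S(MW+G)\cdot\nabla^\rho\xi=0\quad\text{for all $\xi$ vanishing near }|Y|=1/2 .
\]
Then the following hold uniformly in $\rho$, with the left sides taken over any smaller concentric cylinder.
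\begin{enumerate}
\item[(a)] $\|W\|_{L^2H^1}+\|\nabla_Y\vp(\cdot,1)\|_{H^{1/2}}\lesssim\|W\|_{L^2(S)}+\|G\|_{L^2H^1}$.
\item[(b)] If $G=0$, then $\|W\|_{L^\infty H^{3/2}}\lesssim\|W\|_{L^2(S)}$.
\item[(c)] If $G=0$ and $M$ is also bounded in $L^2H^{s-1}$, then $\|\nabla_Y\vp(\cdot,1)\|_{H^{s-3/2}}\lesssim\|W\|_{L^2(S)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subtract the mean of $\vp$, so that $\|\vp\|_{L^2}\lesssim\|W\|_{L^2}$. Extend $M$ to $Y\in\R^2$, equal to the identity for large $Y$. Let $\zeta(Y)$ be a cutoff, $w=\nabla^\rho(\zeta\vp)$ and $\Lambda=(1-\Delta_Y)^{1/2}$. Testing with $\zeta\Lambda^{2m}(\zeta\vp)$, as usual after mollifying in $Y$, we get in $L^2$ norms
\[
\|\Lambda^mw\|\lesssim\|[\Lambda^m,M]w\|+\|\Lambda^m(\vp M\nabla\zeta-\zeta G)\|+\|\Lambda^{m-1}((MW+G)\cdot\nabla\zeta)\|+\|\vp\| .
\]
For $m=1,2$ the commutator is $O(\|\Lambda^{m-1}w\|)$, because $s-\frac32>2$. With nested cutoffs this bounds $W$ in $L^2H^1$, and in $L^2H^2$ if $G=0$. Since $\p_Z\nabla_Y\vp=\rho\nabla_YW_3$, a bound for $W$ in $L^2H^m$ gives a bound for $\nabla_Y\vp$ in $C_ZH^{m-1/2}$. This proves (a).

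If $G=0$, the equation reads $\p_Z(MW)_3=-\rho\sum_{i\le2}\p_i(MW)_i$. So $(MW)_3$, like $W_1$ and $W_2$, is bounded in $L^\infty H^{3/2}$. Solving for $W_3$ gives (b). In particular $W$ and $\vp$ are bounded pointwise.

For (c) take $m=s-1<3$. By the Kato--Ponce inequality \cite{KP},
\[
\|[\Lambda^m,M]w\|\lesssim\|\nabla_YM\|_{L^\infty}\|w\|_{L^2H^{m-1}}+\|M-I\|_{L^2H^m}\|w\|_{L^\infty}.
\]
The product $\vp M\nabla\zeta$ obeys the analogous tame bound. Hence $W$ is bounded in $L^2H^{s-1}$, and (c) follows.
\end{proof}

\section{Construction of the initial data}\label{sec3}

Fix $\nu>0$ and $k>k_*$. Choose $a$ and $\gamma$, and define $\mu$, by
\begin{equation}\label{par}
\tfrac12<a<\min\{\alpha(k),\tfrac34\},\qquad0<\gamma<2a-1,\qquad\mu=1+\tfrac\gamma2-a\in(0,\tfrac12).
\end{equation}
This is the only place where $k>k_*$ is used. We start the plasma from rest and prepare it by a body force during $0\le t\le1$. Its state at $t=1$ will be the initial datum of Theorem \ref{thm1}. In this way the compatibility conditions of all orders are satisfied.

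\subsection{The reference domain}
Take a round solid torus in $\mathcal D$, centered at $0$, whose axis is the $y_2$-axis. Over a small disc in the $y$-plane, the wall of its hole consists of two graphs $z=\pm f_0(y)$. Replace $f_0$ by a smooth function $f_*\le f_0$ which is even in $y_1$ and $y_2$, positive for $y\ne0$, equal to $f_0$ near the edge of the disc, and equal to $ky_1^2+y_2^2$ near $0$. The resulting solid is the immersed manifold $\Omega$. It has two boundary points $x_\pm$ lying over the origin.

If $\eta:\Omega\to\R^3$ is symmetric and $C^2$-close to $\mathrm{id}$, the images of the two sheets are graphs $z=\pm f(y)$ near the origin, with $f$ even and uniformly convex. Hence $\eta$ is an embedding onto a ring as soon as
\[
\ell:=f(0)=\eta^3(x_+)>0 .
\]

\subsection{The velocity field}
Let $\zeta$ be a radial cutoff with small support, equal to $1$ near $0$. Define $U_0=\pm\curl(\zeta y_1e_2)$ near $x_\pm$, and $U_0=0$ elsewhere. This field is symmetric and divergence-free, and it equals $\pm e_3$ near $x_\pm$.

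\begin{lemma}\label{lem-eig}
There are $\lambda_0\ge0$ and a smooth symmetric pair $(U,\Pi)$ with $U(x_+)=-e_3$ and
\[
-\nu\Delta U+\nabla\Pi=\lambda_0U,\quad\dv U=0\ \text{ in }\Omega,\qquad\nu\Def U\,N=\Pi N\ \text{ on }\Gamma .
\]
\end{lemma}

\begin{proof}
On symmetric divergence-free fields, the form $\frac\nu2(\Def\cdot,\Def\cdot)$ defines a nonnegative self-adjoint operator with compact resolvent. Its eigenfunctions are smooth solutions of the stated system, and its graph norm controls the $H^2$ norm.

Let $\mathsf d$ be a smooth symmetric function on $\Omega$ equal to $-\operatorname{dist}(\cdot,\Gamma)$ near $\Gamma$. For a smooth field $b$, the field $\curl(\mathsf d^2b/2)$ vanishes on $\Gamma$ and has viscous traction $\nu N\times b$ there. Choose $b$ to cancel the tangential traction of $U_0$, and symmetrize. We obtain an element of the domain of the operator which equals $e_3$ at $x_+$. Its eigenfunction expansion converges in $H^2\subset C^0$, so some eigenfunction does not vanish at $x_+$. By symmetry its value there is parallel to $e_3$.
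\end{proof}

Fix a smooth nondecreasing function $\chi(t)$ with $\chi=0$ for $t\le1/2$ and $\chi=1$ for $t\ge1$. Put
\[
X^L=(v^L,q^L)=\ep\chi e^{-\lambda_0t}(U,\Pi),\qquad F^L=\ep\chi'e^{-\lambda_0t}U .
\]
Then $\mathcal LX^L=(F^L,0,0)$, and $F^L=0$ for $t\ge1$.

\subsection{The initial domain and magnetic field}
Let $\Psi$ be the flow of $U_0$ at time $\ep\int_0^3\chi e^{-\lambda_0t}dt$, taken on each of the two sheets separately. For a parameter $|p|\le\ep^{3/4}$, let
\begin{equation}\label{eta0}
\eta_0=\operatorname{diag}\big(1+p,(1+p)^{-1},1\big)\circ\Psi .
\end{equation}
This is a symmetric, volume-preserving embedding. The parameter $p$ will adjust the final aspect ratio.

Finally let $B=\nabla\mathsf d\times e_2$. This field is divergence-free, tangent to $\Gamma$, and not identically zero on $\Gamma$. Each reflection maps it to $\pm B$. The magnetic field in the plasma will be the push-forward of $\ep B$.

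\section{\emph{A priori} estimates}\label{sec4}

\subsection{The problem in Lagrangian coordinates}
Let $\eta=\eta_0+\int_0^tv$, let $A$ be the adjugate of $\nabla\eta$, and let $\Def_\eta v=\nabla v\,A+(\nabla v\,A)^T$. For an embedding $\eta$, let $h$ be the vacuum field of $\eta(\Omega)$ given by \eqref{wall}, and put
\[
g=g(\eta)=\tfrac12|h|^2\circ\eta\quad\text{on }\Gamma .
\]
Let $\mathcal E$ denote harmonic extension from $\Gamma$ to $\Omega$. We solve
\begin{equation}\label{lag}
\begin{gathered}
v_t-\nu\p_j(A^j_iA^l_i\p_lv)+A^T\nabla q=\mathcal M+F^L,\qquad\p_j(A^j_iv^i)=0\quad\text{in }\Omega,\\
\nu\nabla\eta^T(\Def_\eta v)A^TN=qN\quad\text{on }\Gamma,\\
\mathcal M=\chi\big[\ep^2(B\cdot\nabla)^2\eta-A^T\nabla\mathcal Eg\big].
\end{gathered}
\end{equation}
The second equation says that $\det\nabla\eta$ remains equal to $1$. Define
\[
u\circ\eta=v,\qquad H\circ\eta=\ep B\cdot\nabla\eta,\qquad P\circ\eta=q+\chi\mathcal Eg .
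\]
By Cauchy's formula, $H$ solves the induction equation, is divergence-free and tangent to $\Gamma(t)$, and $(H\cdot\nabla H)\circ\eta=\ep^2(B\cdot\nabla)^2\eta$. So \eqref{lag} is the problem \eqref{mhd}--\eqref{wall} with the body force $F^L$ added and both magnetic forces multiplied by $\chi$. For $t\ge1$ it is exactly \eqref{mhd}--\eqref{wall}.

With $X=(v,q)$, we write \eqref{lag} as
\begin{gather*}
X=\mathcal F(X):=\mathcal L^{-1}\big[\mathcal N(X)+(\mathcal M+F^L,0,0)\big],\\
\mathcal N(X)=\begin{pmatrix}\nu\p_j\big((A^j_iA^l_i-\delta^{jl})\p_lv\big)+(I-A^T)\nabla q\\ \dv\big((I-A)v\big)\\ \nu\big(\Def v-\nabla\eta^T(\Def_\eta v)A^T\big)N\end{pmatrix}.
\end{gather*}
Put $\vartheta=\sup_{t\le\tau}(\|\eta-\mathrm{id}\|_s+\|v\|_{s-2})$.

\begin{lemma}\label{lem-nl}
On the open subset of $\mathbb X_\tau$ where $\vartheta<1$ and all $\eta(t)$, $t\le\tau$, are embeddings into $\mathcal D$, the map $\mathcal F$ is smooth, jointly in $X$ and the data $\eta_0,B,\chi,F^L$. Moreover
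\begin{equation}\label{N1}
\|\mathcal N(X)\|_{\mathbb Y_\tau}\lesssim\vartheta\|X\|_{\mathbb X_\tau},
\end{equation}
and if $X'$ vanishes for $t<\tau_0$, then
\begin{equation}\label{N2}
\|D\mathcal F(X)X'\|_{\mathbb X_\tau}\le\big(C_0\vartheta+C_X(\tau-\tau_0)^{1-\sigma}\big)\|X'\|_{\mathbb X_\tau}.
\end{equation}
Here $C_0$ depends only on $\Omega$, $\nu$ and $s$, and $C_X$ depends on $X$ through $\|X\|_{\mathbb X_\tau}$ and bounds for $g$, $Dg$ and $D^2g$ along the curve $\eta(t)$.
\end{lemma}

\begin{proof}
The map $\mathcal N$ is built from $b\nabla v\in K^{s-1}$, $b\nabla q\in K^{s-2}$ and $bv\in H^{s/2}_tL^2$, where $b$ is a polynomial in $\nabla\eta$ vanishing at $I$. Here we use the Piola identity to write the second component also in the form $b\nabla v$. We have $\cn b\lesssim\vartheta$ and, by \eqref{prod1}, $\|b_t\|_{K^{s-2}}\lesssim\|v\|_{K^s}$. So Lemma \ref{lem-prod} shows that $\mathcal N$ is a continuous polynomial map and gives \eqref{N1}.

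For a variation $X'$, with $\eta'=\int_0^tv'$, we have
\[
\sup_t(\|\eta'\|_s+\|v'\|_{s-2})\lesssim(\tau-\tau_0)^{1/2}\|v'\|_{K^s}.
\]
The variation $b'$ of $b$ satisfies $\cn{b'}\lesssim\cn{\nabla\eta'}$ and $\|b'_t\|_{K^{s-2}}\lesssim\|v'\|_{K^s}+\cn{\nabla\eta'}\|v\|_{K^s}$. Applying Lemma \ref{lem-prod} to $(b',X)$ and to $(b,X')$, we find
\[
\|D\mathcal N(X)X'\|\lesssim\big(\vartheta+(\tau-\tau_0)^{1/2}\|X\|\big)\|X'\| .
\]

Next, $\eta\mapsto g$ is smooth from embeddings in $H^s$ to $H^{s-3/2}(\Gamma)$. Indeed, $h=\Phi h_1/\|h_1\|_{L^2}^2$, where $h_1$ is the tangential harmonic field with unit circulation around the plasma. Near a given embedding, pull the vacuum back to a fixed domain by an $H^s$ diffeomorphism which is affine in $\eta$. As a one-form, $h_1$ becomes a fixed closed form plus the differential of the solution of a Neumann problem. The coefficients of this problem lie in the algebra $H^{s-1}\subset C^1$ and depend smoothly on $\eta$. Elliptic regularity and the implicit function theorem give the claim.

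It follows that $v\mapsto\mathcal M$ is smooth with values in $H^1_tH^{s-2}\subset K^{s-2}$. Its variation is $O(\|X'\|)$ in $H^1_tH^{s-2}$ and $O((\tau-\tau_0)\|X'\|)$ in $L^2_tH^{s-2}$. Interpolation completes the proof of \eqref{N2}.
\end{proof}

We call a solution in $\mathbb X_\tau$ \emph{admissible} if it lies in the open set above and $C_0\vartheta<1/4$. Zero is an admissible solution on $I_{1/2}$ when $\ep$ is small.

\begin{lemma}\label{lem-local}
An admissible solution is unique, extends to a longer interval, and persists and varies smoothly under small smooth changes of the data. It is symmetric, and $u,H,P,h,\Gamma(t)$ are $C^\infty$.
\end{lemma}

\begin{proof}
Let $X$ be admissible on $I_{\tau_0}$, and extend it to $\bar X$ on a longer interval. Consider $X'\mapsto\mathcal F(\bar X+X')-\bar X$ on the unit ball of functions in $\mathbb X_\tau$ vanishing for $t<\tau_0$. As $\tau\downarrow\tau_0$ its value at $0$ tends to zero, and by \eqref{N2} its Lipschitz constant becomes less than $1/2$. This gives continuation and uniqueness, and uniqueness gives symmetry. Applying \eqref{N2} on finitely many short intervals shows that $I-D\mathcal F(X)$ is invertible. The implicit function theorem gives persistence and smooth dependence.

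To prove smoothness, let $B_1,\dots,B_m$ be smooth divergence-free fields tangent to $\Gamma$. Let $\phi_c$ be the composition of their flows for times $c_1,\dots,c_m$. Relabeling does not change the Eulerian solution. So $v(\phi_c(x),t+c_0)$ is the velocity of the admissible solution with relabeled and time-shifted data, and these data depend smoothly on $(c_0,\dots,c_m)$. Differentiating at $0$ gives
\[
\p_t^j(B_1\cdot\nabla)\cdots(B_m\cdot\nabla)v\in K^s\qquad\text{for all }j,m .
\]
Such fields span the tangent planes of $\Gamma$. Hence $\Gamma(t)$ and $u|_{\Gamma(t)}$, and therefore $h$, are smooth in space and time. Also $v\in L^\infty_tH^3$.

Suppose that $v,\eta\in L^\infty_tH^m$ with $m\ge3$. Interpolating with the $L^2$ bounds for $\p_t^jv$ and $(B\cdot\nabla)^j\eta$, $j$ large, we get $v_t,(B\cdot\nabla)^2\eta\in L^\infty_tH^{m-1}$. So $u$ solves a stationary Stokes system in a smooth domain, with smooth Dirichlet data and right side in $H^{m-1}$. Thus $u\in L^\infty_tH^{m+1}$. Its flow $\eta$ then lies in the same space \cite{EM}, and so does $v=u\circ\eta$. Induction on $m$ finishes the proof.
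\end{proof}

\subsection{Estimates up to contact}
Write $v=v^L+w$, $\ell(t)=\eta^3(x_+,t)$ and $\delta(t)=\ell(t)/\ep$. We consider an admissible solution on $I_\tau$, $\tau\le4$, under the \emph{a priori} assumption
\begin{equation}\label{ass}
\|w(t)\|_{s-2}+\Big\|\int_0^tw\Big\|_s\le\ep^{3/2},\qquad\|v(t)\|_{s-1}\le\ell(t)^{-1/2}\qquad(t\le\tau).
\end{equation}
It implies $\vartheta\lesssim\ep^{3/4}$ and
\begin{equation}\label{gap1}
\delta(t)=\int_t^3\chi e^{-\lambda_0t'}dt'+O(\ep^{1/2}),\qquad\delta'(t)=-\chi e^{-\lambda_0t}+O(\ep^{1/2}).
\end{equation}
Hence $\delta\approx1$ on $[0,1]$ and $-\delta'\approx1$ afterwards, so that
\begin{equation}\label{gap2}
\delta(t)\approx\delta(t_1)+t_1-t\qquad(0\le t\le t_1\le\tau).
\end{equation}

\begin{proposition}\label{prop}
If $\ep$ is small, $|\Phi|\le\ep^2$ and \eqref{ass} holds, then for $0\le t\le\tau$,
\begin{gather}
\|X-X^L\|_{\mathbb X_t}\lesssim\ep^{7/4}\delta(t)^{-\mu},\label{main1}\\
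\int_t^\tau\big(\|w\|_s+\|w_t\|_{s-2}\big)\,dt'\lesssim\ep^{7/4}\delta(t)^{1/2-\mu}.\label{main2}
\end{gather}
\end{proposition}

The proof rests on two lemmas about the vacuum. For a ring, let $\vp$ be the harmonic function in $V^+=V\cap\{y_2>0\}$ with $\vp=0$ on $\Sigma$, $\vp=1$ on $\Sigma'$, and zero normal derivative on the rest of the boundary. By reflection, $\nabla\vp$ extends to a tangential harmonic field on $V$. By Green's formula its flux through $\Sigma$ equals its energy in $V^+$. Thus
\begin{equation}\label{hphi}
h=\frac\Phi{\mathsf e}\nabla\vp,\qquad\mathsf e=\int_{V^+}|\nabla\vp|^2,\qquad0\le\vp\le1\ \text{ in }V^+ .
\end{equation}
In the neck $N_R=\{r<R,\ |z|<f(y)\}$ we regard $\vp$ as an odd function of $y_2$. It is even in $z$. The first lemma is static and holds for every aspect ratio.

\begin{lemma}\label{lem-barrier}
Consider rings whose boundaries have parametrizations bounded in $C^{2,\gamma}$ and sufficiently $C^2$-close to a fixed symmetric splash surface. Let $\ell=f(0)$, let $Q$ be the quadratic part of $f$ at $0$, and let $\alpha,\psi$ correspond to $Q$. There are $R,K_1>0$ such that, uniformly for small $\ell$, $\mathsf e\approx1$ and
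\[
|\vp|\lesssim(\ell+r^2)^{\alpha/2}\ \text{ in }N_R,\qquad\vp\gtrsim r^\alpha\psi\ \text{ in }N_R\cap\{y_2>0,\ r\ge K_1\sqrt\ell\}.
\]
In particular $\|h\|_{L^\infty(\Gamma(t))}\gtrsim|\Phi|\,\ell^{(\alpha-1)/2}$.
\end{lemma}

\begin{proof}
Let $r_0=K\sqrt\ell$, with $K$ large and $R$ small. We work in $\mathcal R=N_R\cap\{y_2>0,\ r>r_0\}$, where $f\approx r^2$. For a function $U(y)$ put
\[
\mathcal W[U]=U-\tfrac12z^2J,\qquad J=\Delta_yU-\tfrac12LU .
\]
Then $\Delta\mathcal W=\frac12LU-\frac12z^2\Delta_yJ$, and on $z=f$,
\[
\p_z\mathcal W-\nabla f\cdot\nabla_y\mathcal W=-\tfrac12Q\,LU-(f-Q)J-\nabla(f-Q)\cdot\nabla U+\tfrac12f^2\nabla f\cdot\nabla J .
\]
We apply this to
\[
U_\pm=r^\alpha\psi\,\big(1\mp r^{\gamma/2}\pm2(r_0/r)^{\gamma/2}\big).
\]
By \eqref{Lr}, $\mp LU_\pm\approx\omega r^{\alpha-2}\psi$ with $\omega=r^{\gamma/2}+(r_0/r)^{\gamma/2}$. We have $f-Q=O(\ell+r^{2+\gamma})$ and $\p_1(f-Q)=O(r^{1+\gamma})$. Since $f$ is even in $y_2$, we also have $\p_2(f-Q)=O(r^{1+\gamma}\psi)$. Every derivative of $U_\pm$ or $J$ which is odd in $y_2$ carries a factor $O(\psi)$. Therefore
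\begin{align*}
\Delta\mathcal W[U_\pm]&=\tfrac12LU_\pm+O(r^\alpha\psi),\\
(\p_z-\nabla f\cdot\nabla_y)\mathcal W[U_\pm]&=-\tfrac12Q\,LU_\pm+O\big((r^\gamma+\ell r^{-2})r^\alpha\psi\big)\quad\text{on }z=f .
\end{align*}
Now $r^\gamma+\ell r^{-2}\le(R^{\gamma/2}+K^{-2})\,\omega$. So we can fix $R$ and $K$ such that $\mathcal W[U_+]$ is a supersolution and $\mathcal W[U_-]$ a subsolution of the Neumann problem in $\mathcal R$. Moreover $\mathcal W[U_\pm]=U_\pm+O(r^{\alpha+2}\psi)$. In the same way $\mathcal W[r^{-1}]$ is a supersolution, and it lies between $\frac12r^{-1}$ and $2r^{-1}$.

Outside $N_{R/2}$ the domains are uniformly of class $C^{2,\gamma}$, and $\Sigma$ stays away from $\Sigma'$. This gives $\mathsf e\approx1$. It also gives $\vp\approx y_2$ on $\{r=R\}\cap\overline{\mathcal R}$. The upper bound is the Schauder estimate. For the lower bound, reflect evenly across the interface in normal coordinates. This preserves the plane $y_2=0$ and yields a divergence-form equation with $C^\gamma$ coefficients. Then use a Harnack chain starting near $\Sigma'$, followed by the Hopf lemma for such equations \cite{FG}.

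Since $\mathcal W[U_-]\le0$ on $r=r_0$, the comparison principle gives $\vp\ge c\,\mathcal W[U_-]$ in $\mathcal R$. This is the lower bound, with $K_1$ a large multiple of $K$. Next let $m(\rho)$ be the maximum of $\vp$ on $\overline{N_\rho}$, which is attained on $r=\rho$. Comparison gives
\[
\vp\le C\,\mathcal W[U_+]+2m(r_0)r_0\,\mathcal W[r^{-1}]\le Cr^\alpha+4m(r_0)r_0/r\quad\text{in }\mathcal R .
\]
Thus $m(r_0)\le m(8r_0)\le Cr_0^\alpha+\frac12m(r_0)$, and the upper bound follows. Finally, along the upper sheet $\vp$ increases by at least $c\,\ell^{\alpha/2}$ between $y=0$ and $y=(0,K_1\sqrt\ell)$. This proves the last assertion.
\end{proof}

We return to the solution. Let $\alpha_t$ be the exponent of the ring $\eta(\Omega,t)$. For small $\ep$ it is close to $\alpha(k)$, so $\alpha_t>a$.

\begin{lemma}\label{lem-g}
Under \eqref{ass} we have $\|h\|_{L^\infty(V(t))}\lesssim|\Phi|\,\ell^{(\alpha_t-1)/2}$ and
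\[
\|g\|_{s-3/2,\Gamma}\lesssim\Phi^2\ell^{\,a-(3+\gamma)/2},\qquad\|g_t\|_{1/2,\Gamma}\lesssim\Phi^2\ell^{\,a-7/4}.
\]
\end{lemma}

\begin{proof}
On the upper sheet $f_t=u^3-u^1\p_1f-u^2\p_2f$. So \eqref{ass} and the trace theorem give, on $\{r<R\}$,
\begin{equation}\label{fbd}
\|f\|_{H^{s-1/2}}+\|f_t\|_{H^{1+\gamma}}\lesssim1,\qquad\|f_t\|_{H^2}\lesssim\ell^{-1/2}.
\end{equation}
The change between Lagrangian and graph coordinates is bounded in $H^{s-1/2}$, so it preserves the norms in question.

\emph{Step 1: spatial estimates.} Outside $N_{R/8}$ the geometry is uniformly regular, and $\nabla\vp$ is bounded in $H^{s-1}$. For $|y_0|\le R/4$ let $\rho=(\ell+|y_0|^2)^{1/2}$, and consider the cell $|y-y_0|<\rho/2$, $0<z<f(y)$. The function $F(Y)=\rho^{-2}f(y_0+\rho Y)$ satisfies $F\approx1$ and is bounded in $H^{s-1/2}(\{|Y|<1/2\})$. Extend it to $\R^2$ with the same bounds, constant for large $Y$.

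We flatten the cell by $y=y_0+\rho Y$, $z=\rho^2\Theta(Y,Z)$, with either
\[
\Theta=ZF\qquad\text{or}\qquad\Theta=Ze^{-c(1-Z)|D_Y|}F .
\]
For a small fixed $c>0$ both choices have $\Theta_Z\approx1$. Let $\tilde\vp$ be $\vp$ in the new variables and $W=\nabla^\rho\tilde\vp$. Then
\[
\rho\nabla\vp=\big((W_1,W_2)-\rho W_3\nabla_Y\Theta/\Theta_Z,\ W_3/\Theta_Z\big),\qquad dx=\rho^4\Theta_Z\,dY\,dZ .
\]
So $\tilde\vp$ satisfies the equation of Lemma \ref{lem-cell} with $G=0$, where $M$ is a smooth function of $(\rho\nabla_Y\Theta,\Theta_Z)$. For both choices $M$ is bounded in $L^\infty H^{s-3/2}$. For the second it is also bounded in $L^2H^{s-1}$.

By Lemma \ref{lem-barrier} and Caccioppoli's inequality, $\|W\|_{L^2(S)}\lesssim\rho^{\alpha_t}$. Lemma \ref{lem-cell}(b),(c) then give, on smaller cylinders,
\begin{equation}\label{Wbd}
\|W\|_{L^\infty H^{3/2}}+\|\nabla_Y\tilde\vp(\cdot,1)\|_{H^{s-3/2}}\lesssim\rho^{\alpha_t}\le\rho^a .
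\end{equation}
In particular $|\nabla\vp|\lesssim(\ell+r^2)^{(\alpha_t-1)/2}$ in the neck, which is the first assertion.

On the upper sheet $\nabla\vp$ is tangential, so
\begin{equation}\label{trace}
|\nabla\vp|^2=\rho^{-2}\Big(|\nabla_Y\tilde\vp|^2-\frac{\rho^2(\nabla F\cdot\nabla_Y\tilde\vp)^2}{1+\rho^2|\nabla F|^2}\Big)\Big|_{Z=1}.
\end{equation}
This is $O(\rho^{2a-2})$ in $H^{s-3/2}_Y$. After multiplication by a cutoff adapted to the cell, passing from $H^m_Y$ to $H^m_y$ costs at most a factor $C\rho^{1-m}$. So the cell contributes $O(\rho^{2a-3-\gamma})$. We cover the neck by a bounded number of half-size cells for each dyadic $\rho\gtrsim\sqrt\ell$ and use a partition of unity. Summing the geometric series proves the bound for $g$.

\emph{Step 2: the energy of the time derivative.} Let $\bZ$ be a symmetric vector field on $V$ with $\bZ\cdot n=u\cdot n$ on $\Gamma(t)$, vanishing near the wall, and equal to $z(f_t/f)e_3$ in $N_{R/2}$. We obtain it by patching this formula with an extension of $u$. By \eqref{ass} and \eqref{fbd}, outside $N_{R/16}$ it is $O(1)$ in $H^1$ and $O(\ell^{-1/2})$ in $H^2$. In $N_{R/2}$ we have $|\nabla\bZ|\lesssim f^{-1}+|\nabla f_t|$.

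Let $\dot\vp=\vp_t+\bZ\cdot\nabla\vp$ and $\mathbf S=(\dv\bZ)I-\Def\bZ$. Then $\dot\vp=0$ on $\Sigma\cup\Sigma'$. Differentiating the weak formulation along the flow of $\bZ$ gives
\begin{equation}\label{dot}
\int_{V^+}(\nabla\dot\vp+\mathbf S\nabla\vp)\cdot\nabla\xi=0\quad(\xi=0\text{ on }\Sigma\cup\Sigma'),\qquad\mathsf e'=\int_{V^+}\mathbf S\nabla\vp\cdot\nabla\vp .
\end{equation}
In the neck $f\approx\ell+r^2$ and $|\nabla\vp|^2\lesssim f^{a-1}$. Therefore
\begin{gather}
|\mathsf e'|\lesssim1+\int(1+f|\nabla f_t|)f^{a-1}dy\lesssim1,\notag\\
\|\nabla\dot\vp\|_{L^2}^2\le\|\mathbf S\nabla\vp\|_{L^2}^2\lesssim1+\int\big(f^{a-2}+f^a|\nabla f_t|^2\big)dy\lesssim\ell^{\,a-1}.\label{dot2}
\end{gather}

\emph{Step 3: the trace of the time derivative.} Outside $N_{R/8}$, the $H^2$ estimate for \eqref{dot} shows that $(\p_t+\bZ\cdot\nabla)\nabla\vp=\nabla\dot\vp-\nabla\bZ^T\nabla\vp$ is $O(\ell^{-1/2})$ in $H^1$. So $(\p_t+\bZ\cdot\nabla)|\nabla\vp|^2$ is $O(\ell^{-1/2})$ in $H^{1/2}$ on that part of the interface.

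In a cell we freeze $y_0$ and $\rho$ and use $\Theta=ZF$. Then $\tilde\vp_t$ is $\dot\vp$ in the new variables, and it satisfies the equation of Lemma \ref{lem-cell} with $G=M_tW$. By \eqref{fbd},
\[
\|M_t\|_{L^2H^1}\lesssim\|F_t\|_{H^2}\lesssim\rho^{-2}+\rho^{-1}\ell^{-1/2}\lesssim\rho^{-1}\ell^{-1/2}.
\]
As $H^{3/2}_Y$ multiplies $H^1_Y$, \eqref{Wbd} gives $\|G\|_{L^2H^1}\lesssim\rho^{a-1}\ell^{-1/2}$. By \eqref{dot2},
\[
\|\nabla^\rho\tilde\vp_t\|_{L^2(S)}\lesssim\rho^{-1}\ell^{(a-1)/2}\le\rho^{a-1}\ell^{-1/2}.
\]
By Lemma \ref{lem-cell}(a), the time derivative of \eqref{trace} is $O(\rho^{2a-3}\ell^{-1/2})$ in $H^{1/2}_Y$. The cell thus contributes $O(\rho^{2a-5/2}\ell^{-1/2})$ in $H^{1/2}_y$, and the sum over all cells is $O(\ell^{\,a-7/4})$.

Two terms of $g_t$ remain. One comes from $\mathsf e'$, and the other is the tangential derivative $(u-\bZ)\cdot\nabla\frac12|h|^2$. The field $u-\bZ$ is bounded in $H^{1+\gamma}(\Gamma(t))$. So both terms are $O(\|g\|_{3/2,\Gamma})$ in $H^{1/2}$, which suffices because $\gamma<1/2$.
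\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
It is enough to prove \eqref{main1} for $t=\tau$. Since $\ell=\ep\delta$ and $\Phi^2\le\ep^4$, Lemma \ref{lem-g} gives
\[
\|\chi g\|_{s-3/2,\Gamma}\lesssim\ep^2\delta^{-\mu-1/2},\qquad\|(\chi g)_t\|_{1/2,\Gamma}\lesssim\ep^2\delta^{\,a-7/4}.
\]
By \eqref{gap2}, the first bound yields $\|\chi g\|_{L^2_tH^{s-3/2}}\lesssim\ep^2\delta(\tau)^{-\mu}$. Since $a-\frac74<-1$, the second yields $\|\Delta_\kappa(\chi g)(t)\|_{1/2,\Gamma}\lesssim\ep^2\min(\kappa,\delta(t))\,\delta(t)^{a-7/4}$. Hence
\[
\|\chi g\|^2_{H^\sigma_tH^{1/2}}\lesssim\ep^4\int_0^\tau\delta^{\,2a-7/2+2-2\sigma}dt=\ep^4\int_0^\tau\delta^{-2\mu-1}dt\lesssim\ep^4\delta(\tau)^{-2\mu}.
\]
These two bounds control $\chi\nabla\mathcal Eg$ in $K^{s-2}$. With \eqref{prod1} we get
\[
\|\mathcal M\|_{K^{s-2}}\lesssim\ep^2\delta(\tau)^{-\mu}+\ep^2(1+\|X\|_{\mathbb X_\tau}).
\]
Now $\mathcal L(X-X^L)=\mathcal N(X)+(\mathcal M,0,0)$. Lemma \ref{lem-stokes} and \eqref{N1} give
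\[
\|X-X^L\|_{\mathbb X_\tau}\lesssim\ep^{3/4}\big(\ep+\|X-X^L\|_{\mathbb X_\tau}\big)+\ep^2\delta(\tau)^{-\mu},
\]
and \eqref{main1} follows.

By \eqref{gap2}, $[t,\tau]$ splits into intervals of length $O(d_j)$ on which $\delta\approx d_j=2^{-j}\delta(t)$. By \eqref{main1} and the Cauchy--Schwarz inequality, the $j$th interval contributes $O(\ep^{7/4}d_j^{1/2-\mu})$ to the left side of \eqref{main2}. The series converges because $\mu<1/2$.
\end{proof}

\section{Proof of the main theorems}\label{sec5}

\subsection{Proof of Theorem \ref{thm1}}
Let $T_p$ be the supremum of those $\tau\le4$ for which an admissible solution satisfying \eqref{ass} exists. For small $\ep$, Proposition \ref{prop} improves both inequalities in \eqref{ass} by a factor $\frac12$. For the second one, note that $\|v\|_{s-1}\lesssim\ep\delta^{-\mu}$.

Suppose that $\ell(t)$ does not tend to $0$ as $t\uparrow T_p$. Then \eqref{main1} shows that $X\in\mathbb X_{T_p}$, and $\eta(T_p)$ is an embedding. By \eqref{gap1}, $T_p<4$. So Lemma \ref{lem-local} continues the solution and \eqref{ass}, a contradiction. Hence $\ell\to0$, and \eqref{gap1}--\eqref{gap2} give
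\[
T_p=3+O(\ep^{1/2}),\qquad\ell(t)\approx\ep(T_p-t).
\]
By \eqref{main2}, $\eta(t)$ converges in $H^s\subset C^{2,\gamma}$, and
\begin{equation}\label{conv}
\|\eta(T_p)-\eta(t)\|_s\lesssim\ep\,\delta(t)^{1/2-\mu}.
\end{equation}
The fields $v$ and $B\cdot\nabla\eta$ are bounded. So the solution forms a symmetric regular splash.

By \eqref{eta0} and \eqref{conv}, the final aspect ratio is $k_p=k(1+p)^{-4}+O(\ep)$. It is continuous in $p$. Indeed, on compact subintervals of $[0,T_p)$ the solution depends continuously on $p$ by Lemma \ref{lem-local}, and \eqref{conv} is uniform in $p$. The values at $p=\pm\ep^{3/4}$ lie on opposite sides of $k$. We choose $p$ with $k_p=k$.

By \eqref{conv} and Lemma \ref{lem-alpha}, $|\alpha_t-\alpha(k)|\,|\log\ell|\lesssim\ep\delta^{1/2-\mu}|\log(\ep\delta)|\lesssim1$. Thus $\ell^{(\alpha_t-1)/2}\approx\ell^{-\beta}$, and Lemmas \ref{lem-barrier} and \ref{lem-g} give assertion (3). It remains to restrict the solution to $t\ge1$ and to shift time, so that $T=T_p-1$. Smoothness was proved in Lemma \ref{lem-local}, and the bounds on the data follow from \eqref{main1} and (3). \qed

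\subsection{A local momentum balance}
From now on $\nu\ge0$, and constants may depend on the solution. Consider any regular splash, in the coordinates of Definition \ref{def1}. For $t$ near $T$ the two sheets are graphs $z=f_\pm(y,t)$, bounded in $C^{2,\gamma}$. Since $u$ is bounded,
\begin{equation}\label{move}
|f_\pm(y,t)-f_\pm(y,T)|\lesssim T-t .
\end{equation}
Let $N_\rho(t)=\{r<\rho,\ f_-<z<f_+\}$. For a field $h$ on the neck at time $t\le T$, define
\[
E(\rho)=\rho^{-2}\int_{N_\rho(t)}|h|^2dx,\qquad E_\Gamma(\rho)=\int_{r<\rho}|h(y,f_+(y,t))|^2dy .
\]

\begin{lemma}\label{lem-mom}
There is $C$ with the following property. For $K\ge1$, small $\omega>0$, and all sufficiently small $\rho$, there is a time $t\in[T-\omega\rho^2,T)$ at which
\[
E_\Gamma(\rho)\le CK^{-2}E(4K\rho)+C_{K,\omega}\,\rho .
\]
\end{lemma}

\begin{proof}
Take $\zeta_1,\zeta_2\in C_c^\infty(\R^2)$, nonnegative and with equal integrals, such that $\zeta_1\ge1$ on the unit disc and $\zeta_2$ is supported in $\{1<|Y|<2\}$. The function $\zeta=\zeta_1-K^{-2}\zeta_2(\cdot/K)$ has mean zero, so $\zeta=\dv\Xi$ with $\Xi\in C_c^\infty$. Let $\varsigma\in C_c^\infty(\R)$ equal $1$ near $0$. The field
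\[
\xi=\big(-\Xi(y/\rho)\,\varsigma'(z/\rho),\ \zeta(y/\rho)\,\varsigma(z/\rho)\big)
\]
is divergence-free. For $T-t\le\omega\rho^2$ it equals $\zeta(y/\rho)e_3$ on the upper sheet $\Gamma^+$.

Test \eqref{mom} with $\xi$ on the part $\Omega^+$ of the plasma just above $\Gamma^+$, and integrate the viscous term by parts twice. By \eqref{bc},
\begin{multline*}
\frac12\int|h(y,f_+)|^2\zeta(y/\rho)\,dy=\frac d{dt}\int_{\Omega^+}u\cdot\xi-\int_{\Omega^+}(u\otimes u-H\otimes H):\nabla\xi\\
-\nu\int_{\Omega^+}u\cdot\Delta\xi+\nu\int_{\Gamma^+}u\cdot\Def\xi\,n .
\end{multline*}
We have $\int u\cdot\xi=O(\rho^3)$, and the last three terms are $O(\rho)$. Averaging over $[T-\omega\rho^2,T-\omega\rho^2/2]$, we find a time at which the left side is at most $C_{K,\omega}\rho$.

It remains to bound the part containing $\zeta_2$. The tensor $h\otimes h-\frac12|h|^2I$ is divergence-free in the vacuum. Test it with $\zeta_2(y/K\rho)(z-f_-)e_3$, whose gradient is bounded in the neck. As $h\cdot n=0$, we get
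\[
\int|h(y,f_+)|^2\zeta_2(y/K\rho)(f_+-f_-)\,dy\lesssim\int_{N_{4K\rho}}|h|^2 .
\]
By \eqref{move}, $f_+-f_-\approx(K\rho)^2$ on the support of the integrand. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Lemma \ref{lem-barrier} applies for $t$ near $T$, with $\alpha_t\to\alpha(k)<1$. Hence $\|h\|_{L^\infty(\Gamma(t))}\to\infty$.

Suppose that $\alpha(k)<1/2$. By \eqref{move} we can fix $\omega$ so that $K_1\sqrt{\ell(t)}\le\rho/2$ whenever $T-t\le\omega\rho^2$. The trace of $\vp$ on the upper sheet is odd in $y_2$. So Poincar\'e's inequality and the lower bound in Lemma \ref{lem-barrier} give $E_\Gamma(\rho)\ge c\rho^{2\alpha_t}$. The upper bound and Caccioppoli's inequality give $E(4K\rho)\le C(K\rho)^{2\alpha_t}$. At the time provided by Lemma \ref{lem-mom},
\[
\big(c-CK^{2\alpha_t-2}\big)\rho^{2\alpha_t}\le C_{K,\omega}\,\rho .
\]
We fix $K$ large and let $\rho\to0$ to reach a contradiction. \qed

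\subsection{Proof of Theorem \ref{thm3}}
A \emph{neck field} at time $t\le T$ is a square integrable field $h=\nabla\vp$ on $N_\rho(t)$, with $\vp$ harmonic, which is tangent to both sheets away from the contact point. It satisfies
\begin{equation}\label{weak}
\int h\cdot\nabla\xi=0\quad\text{if }\nabla\xi\in L^2\text{ and }\xi=0\text{ near }r=\rho .
\end{equation}
For $t=T$ this follows by truncating $\xi$ and cutting it off at a distance $d$ from the origin, since such a cutoff has Dirichlet energy $O(d^2)$. In particular, for a cutoff $\zeta(y)$ equal to $1$ near $0$,
\begin{equation}\label{cacc}
\int\zeta|h|^2=-\int\vp\,\nabla\zeta\cdot h .
\end{equation}
The right side only involves an annulus.

Let $\psi_j$ be the periodic eigenfunctions of $-(Q\psi')'=\lambda Q\psi$, with $Q$ restricted to the unit circle. Write the eigenvalues as $\alpha_j(\alpha_j+2)$, where $0=\alpha_0<\alpha_1\le\dots$. After a rotation $Q$ is a multiple of $ky_1^2+y_2^2$ with $k\le1$. So Lemma \ref{lem-alpha} gives $\alpha_1\le\sqrt2-1<1/2$, as in \cite{DLY2}. Let $\mathcal B=(0,1/2)\setminus\{\alpha_j\}$. For $b\in\mathcal B$ consider the condition
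\begin{equation}\label{P}
E(\rho)<4^bE(\rho/2).
\end{equation}

\begin{lemma}\label{lem-three}
For $b\in\mathcal B$ there are $\rho_b,\omega,c>0$ with the following property. Let $\rho\le\rho_b$ and $0\le T-t\le\omega\rho^2$. If a neck field satisfies \eqref{P} at scale $\rho$, then it satisfies \eqref{P} at scale $\rho/2$, and $E_\Gamma(\rho)\ge cE(\rho)$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\rho_n\to0$, $(T-t_n)/\rho_n^2\to0$ and $c_n\to0$. Normalize $E(\rho_n/2)=1$, and rescale by $y=\rho_nY$, $z=\rho_n^2Z$. Then
\[
E(\rho_n)=\int\big(|\nabla_Y\vp_n|^2+\rho_n^{-2}|\p_Z\vp_n|^2\big)\,dY\,dZ<4^b .
\]
By \eqref{move} and the $C^2$ bounds, the rescaled sheets converge in $C^1$ to $Z=Q_\pm(Y)$. Subtract constants and pass to a subsequence. On each annulus $d<|Y|<1$, flattened to a fixed product, $\vp_n$ then converges weakly in $H^1$ to a function $U(Y)$. The convergence is strong in $L^2$, also for the traces.

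Testing with functions of $Y$ gives $\dv(Q\nabla U)=0$ for $0<|Y|<1$, and we have $\int Q|\nabla U|^2<\infty$. Finite energy excludes the modes $|Y|^{-2-\alpha_j}\psi_j$. So $U=\sum_ju_j|Y|^{\alpha_j}\psi_j$, and by orthogonality
\[
E_\infty(R):=R^{-2}\int_{|Y|<R}2Q|\nabla U|^2=\sum_{j\ge1}p_j(2R)^{2\alpha_j},\qquad p_j\ge0 .
\]
By lower semicontinuity, $E_\infty(1)\le4^b$. We may pass to the limit on the right side of \eqref{cacc}, and $U$ satisfies the corresponding weighted identity. Hence $E(R\rho_n)\to E_\infty(R)$ for $R<1$. In particular $\sum p_j=1$.

If \eqref{P} failed at scale $\rho_n/2$ along a subsequence, we would have $E_\infty(1/4)\le4^{-b}$. Then
\[
\sum_jp_j\big(4^{\alpha_j-b}+4^{b-\alpha_j}\big)\le2,
\]
which is impossible because no $\alpha_j$ equals $b$. Finally, $E_\Gamma(\rho_n)$ controls the Dirichlet integral of the trace of $\vp_n$, and $U$ is not constant. So $\liminf E_\Gamma(\rho_n)>0$, and the second conclusion cannot fail either.
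\end{proof}

For $t=T$ the lemma concerns only $\Gamma_*$. It shows that a field $h\in\mathcal H$ belongs to $\mathcal H_0$ if and only if \eqref{P} fails for all $b\in\mathcal B$ and all $\rho\le\rho_b$. Indeed, such failure gives $E(\rho)=O(\rho^{2b})$ for all $b\in\mathcal B$. Conversely, if \eqref{P} holds once, iteration gives $E(2^{-n}\rho)\gtrsim4^{-bn}$, and $h\notin\mathcal H_0$. Since \eqref{P} is an open condition, the subspace $\mathcal H_0$ is closed.

\emph{The subspace $\mathcal H_0$ is proper.} Fix $b\in\mathcal B$ with $b>\alpha_1$. Let $\vp$ minimize the Dirichlet integral on $N_\rho(T)$ with data $(r/\rho)^{\alpha_1}\psi_1$ on $r=\rho$. As $\rho\to0$, the preceding compactness argument applies, with limit $U=|Y|^{\alpha_1}\psi_1$. Minimality gives $\limsup E(\rho)\le E_\infty(1)=4^{\alpha_1}\lim E(\rho/2)$. So for a small fixed $\rho$, $\nabla\vp$ satisfies \eqref{P} at scale $\rho$, and hence at scale $\rho/2$. It suffices to approximate $\nabla\vp$ in $L^2(N_{\rho/2})$ by elements of $\mathcal H$.

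We use Runge's duality argument. Let $G\in L^2(N_{\rho/2})$, extended by zero, be orthogonal to $\mathcal H$. Among functions on $V_*$ with square integrable gradient and zero trace on $\p\mathcal D$, let $w$ solve $\int\nabla w\cdot\nabla\xi=\int G\cdot\nabla\xi$ for all $\xi$. A gradient orthogonal to the gradients of all these functions belongs to $\mathcal H$, so both sides vanish for it. Thus the identity holds for all $\xi$ with $\nabla\xi\in L^2$. It follows that $w$ is harmonic in the connected set $V_*\setminus\overline{N_{\rho/2}}$ and has zero Cauchy data on $\p\mathcal D$. So $w$ vanishes on that set. Take $\xi=\zeta\vp$, with $\zeta=1$ on $N_{\rho/2}$. By \eqref{weak}, $\int G\cdot\nabla\vp=\int\nabla w\cdot\nabla\vp=0$. This proves the approximation, and assertion (1).

\emph{Proof of assertion (2).} By boundary Schauder estimates, $h(t)$ is bounded in $C^1$ up to the interface away from the contact point. Hence $h_*\in\mathcal H$. By \eqref{cacc}, for each fixed $\rho$ the quantity $E(\rho)$ of $h(t)$ converges to that of $h_*$.

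Suppose that $h_*\notin\mathcal H_0$. Then $h_*$ satisfies \eqref{P} for some $b\in\mathcal B$ at some scale $\rho_1\le\rho_b$, and so does $h(t)$ for all $t$ near $T$. Let $K$ be a power of $2$, let $\rho=2^{-n}\rho_1$ with $n$ large, and let $T-t\le\omega\rho^2$. Iterating Lemma \ref{lem-three} from $\rho_1$ down to $\rho$ gives
\[
E(\rho)\gtrsim\rho^{2b},\qquad E(4K\rho)\le(4K)^{2b}E(\rho),\qquad E_\Gamma(\rho)\ge cE(\rho).
\]
For $K$ large, Lemma \ref{lem-mom} now yields $\rho^{2b}\lesssim\rho$. This is false for large $n$, since $b<1/2$.

Finally, assume \eqref{wall}. Then $h=\Phi h_1/\|h_1\|^2_{L^2}$, where $h_1(t)$ minimizes the $L^2$ norm among curl-free fields with unit circulation around the plasma. Comparison with the Biot--Savart field of a fixed core curve bounds this norm, and the unit circulation bounds it from below. Any two limits of $h_1(t)$ have the same circulations, so they differ by a gradient. This gradient is harmonic and tangent to the whole boundary, so it vanishes by the argument for \eqref{weak}. Thus $h_1(t)$ converges, and by \eqref{cacc} so does its norm. \qed

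\begin{thebibliography}{99}

\bibitem{ADN} {\sc S.~Agmon, A.~Douglis, and L.~Nirenberg}, {\em Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math., 17 (1964), pp.~35--92.

\bibitem{Ang} {\sc S.~Angenent}, {\em Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A, 115 (1990), pp.~91--107.

\bibitem{Beale} {\sc J.~T. Beale}, {\em The initial value problem for the Navier--Stokes equations with a free surface}, Comm. Pure Appl. Math., 34 (1981), pp.~359--392.

\bibitem{CCFGG1} {\sc A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, and J.~G\'omez-Serrano}, {\em Finite time singularities for the free boundary incompressible Euler equations}, Ann. of Math., 178 (2013), pp.~1061--1134.

\bibitem{CCFGG2} {\sc A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, and J.~G\'omez-Serrano}, {\em Splash singularities for the free boundary Navier--Stokes equations}, Ann. PDE, 5 (2019), Paper No.~12.

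\bibitem{CEH} {\sc D.~C\'ordoba, A.~Enciso, and M.~Hernandez}, {\em Splash--squeeze singularities and analytic breakdown in ideal incompressible MHD}, arXiv:2512.02144.

\bibitem{CS1} {\sc D.~Coutand and S.~Shkoller}, {\em On the finite-time splash and splat singularities for the 3-D free-surface Euler equations}, Comm. Math. Phys., 325 (2014), pp.~143--183.

\bibitem{CS2} {\sc D.~Coutand and S.~Shkoller}, {\em On the impossibility of finite-time splash singularities for vortex sheets}, Arch. Ration. Mech. Anal., 221 (2016), pp.~987--1033.

\bibitem{CS3} {\sc D.~Coutand and S.~Shkoller}, {\em On the splash singularity for the free-surface of a Navier--Stokes fluid}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire, 36 (2019), pp.~475--503.

\bibitem{DLY1} {\sc H.~Dong, Y.~Y. Li, and Z.~Yang}, {\em Optimal gradient estimates of solutions to the insulated conductivity problem in dimension greater than two}, arXiv:2110.11313.

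\bibitem{DLY2} {\sc H.~Dong, Y.~Y. Li, and Z.~Yang}, {\em Gradient estimates for the insulated conductivity problem: the non-umbilical case}, arXiv:2203.10081.

\bibitem{EM} {\sc D.~G. Ebin and J.~Marsden}, {\em Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math., 92 (1970), pp.~102--163.

\bibitem{FIL} {\sc C.~Fefferman, A.~D. Ionescu, and V.~Lie}, {\em On the absence of splash singularities in the case of two-fluid interfaces}, Duke Math. J., 165 (2016), pp.~417--462.

\bibitem{FG} {\sc R.~Finn and D.~Gilbarg}, {\em Asymptotic behavior and uniqueness of plane subsonic flows}, Comm. Pure Appl. Math., 10 (1957), pp.~23--63.

\bibitem{Hao} {\sc C.~Hao}, {\em A conditional no-splash criterion for two-fluid Euler--MHD interface}, arXiv:2610.38555.

\bibitem{HY} {\sc C.~Hao and S.~Yang}, {\em Splash singularity for the free boundary incompressible viscous MHD}, arXiv:2304.06893.

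\bibitem{HLZ} {\sc G.~Hong, T.~Luo, and Z.~Zhao}, {\em On the splash singularity for the free-boundary problem of the viscous and non-resistive incompressible magnetohydrodynamic equations in 3D}, arXiv:2309.09747.

\bibitem{KP} {\sc T.~Kato and G.~Ponce}, {\em Commutator estimates and the Euler and Navier--Stokes equations}, Comm. Pure Appl. Math., 41 (1988), pp.~891--907.

\bibitem{Lannes} {\sc D.~Lannes}, {\em Well-posedness of the water-waves equations}, J. Amer. Math. Soc., 18 (2005), pp.~605--654.

\bibitem{LZ} {\sc H.~Li and Y.~Zhao}, {\em Optimal gradient estimates for the insulated conductivity problem with general convex inclusions case}, arXiv:2404.17201.

\bibitem{LM} {\sc J.-L. Lions and E.~Magenes}, {\em Non-Homogeneous Boundary Value Problems and Applications, Vols. I, II}, Springer, 1972.

\bibitem{LX} {\sc S.~Liu and Z.~Xin}, {\em On the free boundary problems for the ideal incompressible MHD equations}, arXiv:2311.06581.

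\bibitem{LY} {\sc T.~Luo and S.~Yang}, {\em Low-regularity a priori estimates, blow-up criterion, and self-intersection singularities for free-boundary ideal magnetohydrodynamics with surface tension}, arXiv:2607.00891.

\bibitem{ST} {\sc P.~Secchi and Y.~Trakhinin}, {\em Well-posedness of the plasma-vacuum interface problem}, Nonlinearity, 27 (2014), pp.~105--169.

\bibitem{Simon} {\sc L.~Simon}, {\em Isolated singularities of extrema of geometric variational problems}, in Harmonic Mappings and Minimal Immersions, Lecture Notes in Math. 1161, Springer, 1985, pp.~206--277.

\bibitem{Sol2} {\sc V.~A. Solonnikov}, {\em Free boundary problems of magnetohydrodynamics in multi-connected domains}, Interfaces Free Bound., 14 (2012), pp.~569--602.

\bibitem{SWZ} {\sc Y.~Sun, W.~Wang, and Z.~Zhang}, {\em Well-posedness of the plasma-vacuum interface problem for ideal incompressible MHD}, Arch. Ration. Mech. Anal., 234 (2019), pp.~81--113.

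\bibitem{Yun} {\sc K.~Yun}, {\em An optimal estimate for electric fields on the shortest line segment between two spherical insulators in three dimensions}, J. Differential Equations, 261 (2016), pp.~148--188.

\end{thebibliography}

\end{document}
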